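\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\geo}{\mathrm{geo}}
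\newcommand{\syn}{\mathrm{syn}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Cons}{Cons}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\colim}{colim}

\begin{document}
\title{De Rham sheaves and syntomic modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, on varieties over a finite extension of $\Qp$, the bounded derived category of constructible $\Qp$-sheaves with de Rham stalks has the six operations and a perverse t-structure, and that its Ext groups compute the syntomic cohomology of Nekovář and Nizioł. We then show that the constructible syntomic modules of Déglise and Nizioł are exactly the objects of geometric origin of this category. This answers in all dimensions their question on the relation between syntomic modules and de Rham local systems, and it gives syntomic modules a standard and a perverse t-structure.
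\end{abstract}

\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\Qp$ and let $X$ be a variety over $K$. The syntomic cohomology $\HH^i_\syn(X,r)$ of Nekovář and Nizioł \cite{NN} is the $p$-adic counterpart of Deligne--Beilinson cohomology. Déglise and Nizioł \cite{DN} showed that it is a group of morphisms in the derived category of de Rham (equivalently, potentially semistable) representations of $G_K$, which play the role of mixed Hodge structures. Over the complex numbers there is also a relative theory: Saito's mixed Hodge modules \cite{Sai} form an abelian category on each variety, their derived categories have the six operations, and absolute Hodge cohomology is an Ext group between Tate twists. Our first result provides $p$-adic coefficients with these three properties. Let $\Cons_\dR(X)$ be the abelian category of constructible $\Qp$-sheaves on $X$ whose stalks at all closed points are de Rham representations.

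\begin{thm*}[Theorem \ref{six}, Proposition \ref{perv} and Corollary \ref{syncoh}]
The categories $\D_\dR(X):=\D^b(\Cons_\dR(X))$ have the six operations and a perverse t-structure, compatibly with those of the underlying étale complexes. The simple perverse objects are the intersection complexes of irreducible de Rham local systems. For all $i$ and all $r\geqslant 0$,
\[\HH^i_\syn(X,r)\simeq \Ext^i_{\Cons_\dR(X)}(\Qp,\Qp(r)).\]
\end{thm*}

De Rham representations are not stable under extensions. Hence $\D_\dR(X)$ is not a full subcategory of $\D^b_c(X,\Qp)$, and the operations cannot be obtained by restriction. We prove instead that, after tensoring with the regular representation, morphisms in $\D_\dR(X)$ are the morphisms of complexes on $X_{\ov K}$ (Theorem \ref{key}), and we deduce that all the required adjoints exist. The proof combines Petrov's theorem that every $p$-adic local system embeds geometrically in a de Rham one \cite{Pet} with Nori's method for killing cohomology classes of constructible sheaves \cite{Nor}. That method was adapted to $\ell$-adic sheaves by Barrett \cite{Bar}, and to mixed Hodge modules and Nori motives by Tubach \cite{Tub1}; in those settings the operations were already available. Our construction works for any Tannakian category of Galois representations containing the de Rham ones, for instance for Hodge--Tate representations.

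Several recent works address related problems. Cohomology of de Rham local systems on smooth varieties is de Rham by \cite{DLLZ}. Riemann--Hilbert functors between constructible $p$-adic complexes and filtered $\mathcal D$-modules are due to Bhatt and Lurie (see \cite{Bha}) and to Wiersig \cite{Wie}. Hauck \cite{Hau} and Kipp \cite{Kip} construct syntomic coefficients on rigid analytic varieties and on formal schemes, as quasi-coherent sheaves on suitable stacks. To our knowledge, none of these gives an abelian category of constructible coefficients with the properties above.

\medskip
Déglise and Nizioł proposed, as an approximation to $p$-adic Hodge modules, the category of \emph{syntomic modules} on $X$. These are the modules over the motivic ring spectrum that represents syntomic cohomology. They inherit the six operations from motives, but the definition provides no t-structure and no description of the objects as sheaves. The introduction of \cite{DN} singles out the question of how they are related to filtered $(\varphi,N,G_K)$-modules and to the known kinds of smooth $p$-adic sheaves. It is treated there only for $X=\Spec K$, where constructible syntomic modules are shown to form a full subcategory of $\D_\dR(\Spec K)$. Our second result gives the embedding over any base and determines its image.

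\begin{thm*}[Theorem \ref{main}, Corollary \ref{tstr} and Proposition \ref{compare}]
Constructible syntomic modules on $X$ embed fully faithfully in $\D_\dR(X)$. A complex is in the image if and only if, on the strata of some stratification, its cohomology sheaves are lisse and each of their Jordan--Hölder factors is a subquotient of some $\RR^if_*\Qp(j)$ with $f$ smooth and projective. In particular, constructible syntomic modules carry a standard and a perverse t-structure.
\end{thm*}

Full faithfulness follows from the first theorem by an argument of Cisinski and Déglise \cite[Chapter 17]{CD}. The analogous descriptions of the image are due to Ayoub for Betti sheaves \cite{Ayo22}, and to Tubach \cite{Tub2} for Drew's motivic Hodge modules \cite{Dre}. We use their reduction to smooth projective families. Their proofs then conclude by semisimplicity, which fails here already for $\HH^1$ of a Tate curve. We replace it by the following fact: every subquotient of the cohomology of a smooth projective family is a quotient of a sum of such cohomology sheaves (Proposition \ref{obs}). Over finitely generated fields this is André's observability theorem \cite{And}, which grew out of work of Moonen \cite{Moo}. Over a $p$-adic field we obtain it from Honda--Tate theory and canonical lifts.

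We work throughout on generic fibres. We do not treat the crystalline and rigid syntomic coefficients on integral models that are also mentioned in the question of \cite{DN}, and we make no claim about weights.

\subsection*{Organisation of the paper}
Section \ref{s1} collects the results that we use. Section \ref{s2} constructs the operations. Section \ref{s3} identifies syntomic modules, and ends by checking that the ring spectrum coming from our construction is the one of \cite{DN}.

\section{Recollections on $p$-adic sheaves}\label{s1}

\subsection{Constructible sheaves}
Schemes are of finite type over $K$ unless stated otherwise, and $a$ denotes the structural morphism. A bar denotes base change to $\ov K$. We write $\D^b_c(X)$ for the stable $\infty$-category of constructible complexes of $\Qp$-sheaves \cite{BS,HRS} and $\Cons(X)$ for the heart of its standard t-structure. Thus $\Cons(\Spec K)$ is the category $\Rep(G_K)$ of continuous finite-dimensional representations. We omit $a^*$ when tensoring with a representation. Functors are derived, and $f_!$, $f^!$ are considered for separated $f$. We use the following standard facts \cite{SGA,BS}.
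\begin{enumerate}
\item[(C1)] The six operations, and the left adjoint $f_\sharp$ of $f^*$ for smooth $f$, preserve $\D^b_c$ and commute with base change to $\ov K$.
\item[(C2)] For $F,G\in\Cons(X)$, the groups $\Ext^q(\ov F,\ov G)$ computed in $\D^b_c(\ov X)$ belong to $\Rep(G_K)$. They vanish for $q>N(X)$, an integer depending only on $X$. For $V\in\Rep(G_K)$ we have $\Hom(F,G\otimes V)=(\Hom(\ov F,\ov G)\otimes V)^{G_K}$.
\end{enumerate}

\subsection{Filtered objects and ind-objects}\label{filt}
Let $\ccal$ be a stable $\infty$-category with a bounded t-structure of heart $\acal$. The finitely filtered objects with $\mathrm{gr}^i\in\acal[-i]$ for all $i$ form an ordinary category, equivalent to the category $\mathrm C^b(\acal)$ of bounded complexes. Forgetting the filtration induces a functor
\[\mathrm{real}\colon \D^b(\acal)\to\ccal,\]
natural for t-exact functors \cite[3.1]{BBD}. If $\ccal$ is symmetric monoidal and $\acal$ contains the unit and is stable under $\otimes$, these constructions are symmetric monoidal \cite[Section 3]{Rak}. The functor $\mathrm{real}$ is an equivalence if every map $V\to W[q]$, with $V,W\in\acal$ and $q\geqslant2$, is killed by a monomorphism $W\to W'$ of $\acal$ \cite[3.1.16]{BBD}.

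The t-structure extends to $\Ind\ccal$, with heart $\Ind\acal$ and with $\bigcap_n(\Ind\ccal)^{\geqslant n}=0$ \cite[C.2.4.3]{Lur}.

\begin{lem}\label{ind}
Let $\omega\colon\ccal\to\ccal'$ be a conservative t-exact functor between stable $\infty$-categories with bounded t-structures. If $M\in\Ind\ccal$ is bounded below and $\omega M\in\ccal'$, then $M\in\ccal$.
\end{lem}
\begin{proof}
The functor $\omega$ is exact and faithful on $\acal$, so it is exact on $\Ind\acal$ and kills no nonzero object there. Thus $M$ has finitely many nonzero cohomology objects. Being bounded below, it is bounded, and we may assume that $M=\colim M_i$ with $M_i\in\acal$. As $\omega M$ is compact, $\omega M_i\to\omega M$ is onto for some $i$, hence so is $M_i\to M$. Its kernel $Q$ is the filtered union of the objects $Q_j=\ker(M_i\to M_j)$. Now $\omega Q$ lies in the heart of $\ccal'$, so it equals $\omega Q_j$ for some $j$. Therefore $M=M_i/Q_j$.
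\end{proof}

\subsection{De Rham local systems}
We write $\Rep_\dR$ for the category of de Rham representations of $G_K$. It is the category of potentially semistable representations \cite{Ber}, and it is equivalent to that of admissible filtered $(\varphi,N,G_K)$-modules \cite{CF}. By the computation of Ext groups in \cite[Section 2.1]{DN},
\begin{equation}\label{ext2}
\Ext^q_{\Rep_\dR}(\Qp,W)=0\ \text{ for } q>2,\qquad
\Ext^2_{\Rep_\dR}(\Qp,W)=D_{\mathrm{st}}(W)/(N,\,p\varphi-1),
\end{equation}
where the quotient is by the images of the two operators.

\begin{thm}\label{inputs}
Let $S$ be a smooth variety over $K$ and let $L$ be a lisse $\Qp$-sheaf on $S$.
\begin{enumerate}
\item \textup{(Liu--Zhu \cite[Theorem 1.3]{LZ})} The local system $L$ is de Rham if and only if its stalks at closed points are de Rham.
\item \textup{(Diao--Lan--Liu--Zhu \cite[Theorem 1.1]{DLLZ})} If $L$ is de Rham, then so is each $\HH^q(\ov S,L)$.
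\item \textup{(Petrov \cite[Theorem 3]{Pet})} For any $L$, there are a de Rham local system $M$ on $S$ and an injection $\ov L\to\ov M$.
\end{enumerate}
\end{thm}
We need the second part only for curves. The third, whose idea Petrov attributes to Beilinson, is stated in \cite{Pet} with $\ov{\Q}_p$-coefficients. The version above follows by descending to a finite extension of $\Qp$ and restricting scalars. If $S$ is not geometrically connected, one applies it to each component over its field of constants and replaces $M$ by a sum of copies of itself.

\section{The derived category of de Rham sheaves}\label{s2}

In this section $\T\subset\Rep(G_K)$ is a strictly full subcategory that contains $\Rep_\dR$ and is stable under sums, subquotients, tensor products and duals.

\subsection{Embeddings of constructible sheaves}
\begin{defi}
A sheaf $F\in\Cons(X)$ is a \emph{$\T$-sheaf} if $a_*(F|_x)\in\T$ for every closed point $x$ of $X$. We write $\Cons_\T(X)$ for the full subcategory of $\T$-sheaves.
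\end{defi}
For $\T=\Rep_\dR$ this is $\Cons_\dR(X)$, and we speak of \emph{de Rham sheaves}.

\begin{lem}\label{stab}
\begin{enumerate}
\item $\T$-sheaves are stable under finite sums, subquotients, tensor products, duals of lisse sheaves, pullbacks, and $f_!$ for $f$ quasi-finite.
\item If $F,G\in\Cons_\T(X)$, then $\Hom(\ov F,\ov G)\in\T$.
\end{enumerate}
\end{lem}
\begin{proof}
The first part reduces to the case of spectra of finite extensions of $K$. There, sums, subquotients and $f_!$ are covered by the definition. Moreover $F$ is a summand of $a^*a_*F$, and $a_*a^*V=V\otimes a_*\Qp$ with $a_*\Qp$ de Rham. So the $\T$-sheaves are the summands of the $a^*V$ with $V\in\T$, which gives the other cases.

For the second part, $\Hom(\ov F,\ov G)$ is finite-dimensional. Hence it injects into a finite sum of representations $a_*((F|_x)^\vee\otimes G|_x)$ with $x$ closed.
\end{proof}

\begin{lem}\label{jstar}
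Let $j\colon S\to X$ be an immersion with $S$ smooth and connected, and let $M$ be a de Rham local system on $S$. Then $\RR^0j_*M$ is a de Rham sheaf.
\end{lem}
\begin{proof}
By Lemma \ref{stab} we may replace $X$ by the normalisation of the closure of $S$. Let $x\notin S$ be a closed point. Choose a smooth connected affine curve $g\colon C\to X$ and a closed point $c$ above $x$ such that $g$ maps $C^\circ=C\setminus\{c\}$ into $S$. Let $k\colon C^\circ\to C$ be the inclusion and let $M'$ be the pullback of $M$ to $C^\circ$.

The stalk $(\RR^0j_*M)_{\bar x}$ is the space of sections of $M$ on $S\times_XX_{(\bar x)}$. This scheme is connected because $X$ is normal. So the restriction map $(\RR^0j_*M)_{\bar x}\to(\RR^0k_*M')_{\bar c}$ is injective. Next, $\HH^0_c(\ov C,\RR^0k_*M')=0$, because $C$ is affine and the sheaf has no sections with finite support. Hence $a_*((\RR^0k_*M')|_c)$ injects into $\HH^1_c(\ov{C^\circ},M')$. The latter is de Rham by Theorem \ref{inputs} and Poincaré duality. We conclude because the de Rham condition can be checked on an open subgroup.
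\end{proof}

\begin{prop}\label{embed}
Every $F\in\Cons(X)$ admits a monomorphism $F\to G\otimes W$ with $G\in\Cons_\dR(X)$ and $W\in\Rep(G_K)$.
\end{prop}
\begin{proof}
Partition $X$ into smooth connected strata $j_S\colon S\to X$ on which $F$ is lisse. The map $F\to\bigoplus_S\RR^0j_{S*}(F|_S)$ is injective. By Theorem \ref{inputs}, $\ov{F|_S}$ embeds in $\ov{M_S}$ for a de Rham local system $M_S$. So $\ov F$ embeds in $\ov G$, where $G=\bigoplus_S\RR^0j_{S*}M_S$ is de Rham by Lemma \ref{jstar}. Let $W=\Hom(\ov F,\ov G)^\vee$. The canonical map $F\to G\otimes W$ given by (C2) is then injective.
\end{proof}

\begin{cor}\label{generate}
For every $B\in\D^b_c(X)$, the complex $\ov B$ lies in the thick subcategory of $\D^b_c(\ov X)$ generated by the $\ov G$ with $G\in\Cons_\dR(X)$.
\end{cor}
\begin{proof}
We may assume that $B$ is a sheaf. Take $n>N(X)$. Iterating Proposition \ref{embed} gives an exact sequence $0\to B\to I^0\to\dots\to I^n\to Q\to0$ with each $I^k$ of the form $G\otimes W$. Since $\Ext^{n+1}(\ov Q,\ov B)=0$, the complex $\ov{I^\bullet}$ is isomorphic to $\ov B\oplus\ov Q[-n]$.
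\end{proof}

\subsection{Comparison with geometric Ext groups}
The next statement is Nori's \cite[Theorem 1]{Nor}. We include the proof because we need the sheaves to be defined over $K$.

\begin{prop}[Nori]\label{nori}
Every $F\in\Cons(\A^n)$ embeds in some $F'\in\Cons(\A^n)$ with $\HH^q(\ov{\A^n},F')=0$ for all $q>0$.
\end{prop}
\begin{proof}
We argue by induction, the case $n=0$ being trivial. After a linear change of coordinates, $F$ is lisse outside a hypersurface $Z$ which is finite and surjective over $\A^{n-1}$ under the projection $\pi$. Let $F_0\subset F$ be the extension by zero of $F|_{\A^n\setminus Z}$.

In $\mathbb P^1\times\A^{n-1}$, the set $Z$ is closed and disjoint from the section at infinity, and $F_0$ is tamely ramified along this section. So $\pi_*F_0$ commutes with base change \cite[Th.\ finitude, Appendice, 1.3.3]{SGA}. On a geometric fibre, $F_0$ has no cohomology in degrees $\geqslant2$ by Artin vanishing, and none in degree $0$ because $Z$ meets the fibre. Thus $\pi_*F_0=E[-1]$ for a sheaf $E$. The cone $G$ of $\pi^*\pi_*F_0\to F_0$ is then a sheaf, an extension of $\pi^*E$ by $F_0$, and $\pi_*G=0$ by homotopy invariance.

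Let $H$ be the pushout of $F\leftarrow F_0\to G$. It contains $F$, and $H/G=F/F_0$ is supported on $Z$. Hence $P=\pi_*H$ is a sheaf. By induction $P$ embeds in a sheaf $P'$ with no higher geometric cohomology. Let $F'$ be the cokernel of the monomorphism $\pi^*P\to H\oplus\pi^*P'$. Then $H\to F'$ is injective and $\pi_*F'\simeq P'$.
\end{proof}

\begin{cor}\label{efface}
Let $U$ be affine and $F\in\Cons_\T(U)$. There is a monomorphism $F\to F''$ in $\Cons_\T(U)$ that induces zero on $\HH^q(\ov U,-)$ for all $q>0$.
\end{cor}
\begin{proof}
Choose a closed immersion $i\colon U\to\A^n$. Propositions \ref{nori} and \ref{embed} give a monomorphism $i_*F\to G\otimes W$, with $G$ de Rham, that is zero on higher geometric cohomology. It corresponds to an equivariant map $W^\vee\to\Hom(\ov{i_*F},\ov G)$. Write the image of this map as $W_0^\vee$, with $W_0\subset W$. Then $W_0\in\T$ by Lemma \ref{stab}, and our monomorphism factors through $G\otimes W_0$. Over $\ov K$ this sheaf is a direct summand of $G\otimes W$, so $i_*F\to G\otimes W_0$ is still zero on higher geometric cohomology. Take $F''=i^*(G\otimes W_0)$.
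\end{proof}

\begin{defi}
We set $\D_\T(X)=\D^b(\Cons_\T(X))$, the $\infty$-categorical localisation of the category of bounded complexes at the quasi-isomorphisms.
\end{defi}
Pullbacks and tensor products of sheaves are exact. So $\D_\T$ is a contravariant functor with values in symmetric monoidal stable $\infty$-categories, and $\D_\T(\Spec K)=\D^b(\T)$. By Section \ref{filt} there are symmetric monoidal functors
\[\D_\T(X)\to\D^b_c(X)\to\D^b_c(\ov X),\]
natural in $X$. Both are t-exact and conservative. We denote the composite by $\omega$, or by $A\mapsto\ov A$.

\begin{lem}\label{gens}
As a thick subcategory, $\D_\T(X)$ is generated by the sheaves $u_!L$, where $u\colon U\to X$ is étale, $U$ is affine and $L$ is a lisse $\T$-sheaf on $U$.
\end{lem}
\begin{proof}
Let $\ccal$ be the thick subcategory they generate. By a finite Čech resolution, it also contains $u_!L$ when $U$ is only quasi-affine. We show that each $F\in\Cons_\T(X)$ is in $\ccal$ by noetherian induction on the closure $Y$ of its support, with the reduced structure.

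Choose an affine open $X_0\subset X$ such that $Z=X_0\cap Y$ is nonempty, $L=F|_Z$ is lisse, and there is an étale map $Z\to\A^m$. Let $k\colon Z\to X$ be the inclusion. Since $F/k_!L$ is supported on $Y\setminus Z$, it is enough to treat $k_!L$. Extend $Z\to\A^m$ to $X_0$ and put $U=X_0\times_{\A^m}Z$. This scheme is affine, and the projection $u\colon U\to X$ is étale. The projection $r\colon U\to Z$ has a section $\delta$, which is a closed immersion with $u\delta=k$. If $v$ is the complementary open immersion, we have an exact sequence
\[0\to (uv)_!v^*r^*L\to u_!r^*L\to k_!L\to0,\]
whose first two terms are in $\ccal$.
\end{proof}

Let $R\in\Ind\T$ be the regular representation of the Tannakian group of $\T$. Write it as the union of its finite-dimensional subrepresentations $R_\alpha$, and let $\varepsilon\colon R\to\Qp$ be evaluation at the identity. For $V\in\T$, the map $1\otimes\varepsilon\colon(V\otimes R)^{G_K}\to V$ is bijective.

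\begin{thm}\label{key}
For all $A,B\in\D_\T(X)$, the map
\[\theta\colon\colim_\alpha\Hom_{\D_\T(X)}(A,B\otimes R_\alpha)\to\Hom_{\D^b_c(\ov X)}(\ov A,\ov B),\qquad g\mapsto(1\otimes\varepsilon)\circ\ov g,\]
is bijective.
\end{thm}
\begin{proof}
Both sides are cohomological in each variable. We may therefore take $A=u_!L$ as in Lemma \ref{gens} and $B=G[q]$ with $G\in\Cons_\T(X)$. Both sides vanish for $q<0$. For $q\geqslant0$, we get a morphism of $\delta$-functors in $G$,
\[\theta^q\colon E^q(G):=\colim_\alpha\Ext^q_{\Cons_\T(X)}(A\otimes R_\alpha^\vee,G)\to\Ext^q(\ov A,\ov G).\]
The map $\theta^0$ is bijective by (C2), because $\Hom(\ov A,\ov G)\in\T$. By dimension shifting, it suffices to show that on each side any class of positive degree is killed by a monomorphism $G\to G'$ in $\Cons_\T(X)$. For $E^q$ this is a general property of Yoneda Ext groups.

For the right-hand side, put $H=L^\vee\otimes u^*G$ and let $H\to H'$ be given by Corollary \ref{efface}. Define $G'$ as the pushout of
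\[G\leftarrow u_!(L\otimes H)\to u_!(L\otimes H'),\]
where the left map is the counit. It is a $\T$-sheaf, and $G\to G'$ is injective because the right map is. By adjunction, a class in $\Ext^q(\ov A,\ov G)=\HH^q(\ov U,H)$ is the composite of the counit with $u_!(L\otimes c)$ for some $c\colon\Qp\to\ov H[q]$. If $q>0$, then $c$ becomes zero in $\ov{H'}[q]$. Hence the class dies in $\Ext^q(\ov A,\ov{G'})$.
\end{proof}

\subsection{The six operations}
\begin{prop}\label{adj}
Let $\Phi\colon\D_\T(X)\to\D_\T(Y)$ be an exact $\D^b(\T)$-linear functor of finite cohomological amplitude. Let $\ov\Phi\colon\D^b_c(\ov X)\to\D^b_c(\ov Y)$ be an exact $\Qp$-linear functor with a $\D^b(\T)$-linear equivalence $\omega\Phi\simeq\ov\Phi\omega$. Assume that $\ov\Phi$ has a right (resp.\ left) adjoint $\ov\Psi$, and that $\ov\Psi(\ov B)$ comes from $\D^b_c(X)$ for every $B\in\D_\T(Y)$. Then $\Phi$ has a right (resp.\ left) adjoint $\Psi$, and the exchange map between $\omega\Psi$ and $\ov\Psi\omega$ is invertible.
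\end{prop}
\begin{proof}
Consider first right adjoints. The extension of $\Phi$ to ind-objects has a right adjoint $\Psi$. Let $B\in\D_\T(Y)$ and let $e\colon\omega\Psi B\to\ov\Psi\,\ov B$ be the exchange map in $\Ind\D^b_c(\ov X)$. For $A\in\D_\T(X)$, consider the square
\[\begin{tikzcd}
\colim_\alpha\Hom(A,\Psi B\otimes R_\alpha)\ar[r,"\theta"]\ar[d]&\Hom(\ov A,\omega\Psi B)\ar[d]\\
\colim_\alpha\Hom(\Phi A,B\otimes R_\alpha)\ar[r,"\theta"]&\Hom(\ov\Phi\,\ov A,\ov B).
\end{tikzcd}\]
The vertical maps apply $\Phi$, resp.\ $\ov\Phi$, and compose with the counit $\Phi\Psi B\to B$, resp.\ its image under $\omega$. The square commutes by linearity. The horizontal maps are bijective by Theorem \ref{key}, which extends to ind-objects in the second variable. The left map is bijective because $R_\alpha$ is dualisable. So the right map is bijective, and by adjunction this map is $\Hom(\ov A,e)$.

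By Corollary \ref{generate}, the source and target of $e$ both lie in the localising subcategory generated by the objects $\ov A$. Hence $e$ is invertible. Since $\Phi$ has finite amplitude, $\Psi B$ is bounded below. Lemma \ref{ind} now shows that $\Psi B\in\D_\T(X)$.

For left adjoints, apply the same argument to the opposite categories, on which $V\in\T$ acts by $-\otimes V^\vee$. Theorem \ref{key} is unchanged by this, because $\Hom(A,B\otimes R_\alpha)=\Hom(A\otimes R_\alpha^\vee,B)$.
\end{proof}

\begin{thm}\label{six}
The functor $X\mapsto\Ind\D_\T(X)$ is a coefficient system in the sense of \cite{DG}, and so has the six operations. They preserve the subcategories $\D_\T(X)$, and they commute with the functors $\D_\T(X)\to\D^b_c(X)$.
\end{thm}
\begin{proof}
By (C1), Proposition \ref{adj} applies to $f^*$ and to $A\otimes-$. We obtain functors $f_*$, $\sHom(A,-)$ and, for smooth $f$, $f_\sharp$ on the categories $\D_\T$, all commuting with $\omega$.

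Clearly $\D_\T(\emptyset)=0$. Smooth base change, the smooth projection formula, localisation and $\A^1$-invariance each assert that certain canonical maps built from these adjunctions are invertible. They hold because $\omega$ is conservative. The Tate object over $\Spec K$ is a shift of a one-dimensional object of $\T$, so it is invertible. All these properties pass to ind-objects. Thus we have a coefficient system, and \cite{Ayo07} and \cite[Theorem 2.4.50]{CD} provide $f_!$ and $f^!$ with their usual properties.

If $f=gj$ with $j$ an open immersion and $g$ proper, then $f_!=g_*j_\sharp$. So $f_!$ preserves $\D_\T$, commutes with $\omega$ and has finite amplitude. It is linear by the projection formula, and Proposition \ref{adj} then shows that $f^!$ preserves $\D_\T$ and commutes with $\omega$. Finally, the exchange maps for $\D_\T(X)\to\D^b_c(X)$ are invertible because they become so over $\ov K$.
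\end{proof}

In particular, for separated $X$, the functor $\sHom(-,a^!\Qp)$ is a duality on $\D_\T(X)$, since biduality can be checked after applying $\omega$.

\begin{cor}\label{cd}
\begin{enumerate}
\item The six operations on $\D^b_c$ take $\T$-sheaves to complexes whose cohomology sheaves are $\T$-sheaves.
\item For $F,G\in\Cons_\dR(X)$ there is a spectral sequence
\[E_2^{s,t}=\Ext^s_{\Rep_\dR}(\Qp,\Ext^t(\ov F,\ov G))\Rightarrow\Ext^{s+t}_{\Cons_\dR(X)}(F,G).\]
In particular $\Ext^q_{\Cons_\dR(X)}(F,G)=0$ for $q>N(X)+2$.
\end{enumerate}
\end{cor}
\begin{proof}
The first part follows from the theorem. The second follows from \eqref{ext2} and from the formula
\begin{equation}\label{homformula}
\Hom_{\D_\T(X)}(A,B)=\Hom_{\D^b(\T)}(\Qp,a_*\sHom(A,B)),
\end{equation}
in which $\HH^t(a_*\sHom(A,B))=\Hom(\ov A,\ov B[t])$.
\end{proof}

\subsection{The perverse t-structure}
\begin{prop}\label{perv}
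There is a unique t-structure on $\D_\T(X)$ for which $\D_\T(X)\to\D^b_c(X)$ is t-exact when the target has the perverse t-structure. Its heart $\Perv_\T(X)$ is a full subcategory of $\Perv(X)$, stable under subquotients. The simple objects of the heart are the $j_{!*}(L[\dim S])$, where $j\colon S\to X$ is an immersion of a smooth connected scheme and $L$ is an irreducible lisse $\T$-sheaf.
\end{prop}
\begin{proof}
The two halves have to be the preimages of ${}^p\D^{\leqslant0}$ and ${}^p\D^{\geqslant0}$. If $A$ is in the first and $B$ in the second, then $a_*\sHom(A,B)$ is in degrees $\geqslant0$. By \eqref{homformula} we get $\Hom(A,B[-1])=0$ and $\Hom(A,B)=\Hom(\ov A,\ov B)^{G_K}$. This proves orthogonality, and full faithfulness on the heart.

We construct truncations by noetherian induction. Given $A$, choose a nonempty irreducible open $j\colon U\to X$ such that $U_{\mathrm{red}}$ is smooth and $j^*A$ has lisse cohomology sheaves. Let $i$ be the complementary closed immersion. Put
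\[A'=\mathrm{fib}\big(A\to j_*\tau^{>-\dim U}j^*A\big),\qquad A''=\mathrm{fib}\big(A'\to i_*\,{}^p\tau^{>0}i^*A'\big).\]
By \cite[1.4.10]{BBD}, the map $A''\to A$ lifts the perverse truncation ${}^p\tau^{\leqslant0}$ of the underlying complex. So we have a t-structure.

Intermediate extensions in $\Perv_\T$ lift those in $\Perv$, and subquotients of lisse $\T$-sheaves are $\T$-sheaves. The induction on the support in \cite[4.3.1]{BBD} therefore gives each object of $\Perv_\T(X)$ a finite filtration whose graded pieces are of the stated form. These are simple in $\Perv(X)$. Hence a simple subobject in $\Perv(X)$ of an object of $\Perv_\T(X)$ belongs to $\Perv_\T(X)$. Stability under subquotients follows by induction on the length.
\end{proof}

\section{De Rham sheaves of geometric origin}\label{s3}

From now on $\T=\Rep_\dR$.

\subsection{Syntomic modules}
Let $\DM(X)$ be the $\infty$-category of motives with rational coefficients and $\DM_c(X)$ its subcategory of compact objects, which is stable under the six operations. As $-1$ is a sum of squares in $K$, we have $\DM(X)=\mathrm{SH}(X)_\Q$ \cite[16.2.14]{CD}. Over a field of characteristic zero, $\DM_c$ is generated as a thick subcategory by the $f_*\un(j)$ with $f$ smooth and projective \cite[2.2.27]{Ayo07}, and all its objects are dualisable.

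The coefficient system $\mathrm{SH}$ is initial among cocomplete ones \cite{DG}. Theorem \ref{six} therefore gives a colimit-preserving symmetric monoidal realisation
\[\rho\colon\DM(X)\to\Ind\D_\dR(X),\]
which commutes with $f^*$ and $f_\sharp$, and so sends $\DM_c(X)$ to $\D_\dR(X)$. Pullback along a surjective morphism is conservative on $\Ind\D_\dR$: by localisation this reduces to a finite étale cover $f$, for which $\Qp$ is a summand of $f_*\Qp$. Thus $\Ind\D_\dR$ is $\Q$-linear and separated, and by \cite[Theorem 4.4.25]{CD} the functor $\rho$ commutes with the six operations on $\DM_c$.

Let $\rho_*$ be the right adjoint of $\rho$ over $\Spec K$. Then $\ecal=\rho_*\Qp$ is a commutative algebra in $\DM(K)$. Proposition \ref{compare} will show that it is the syntomic ring spectrum of \cite{DN}, so that the following definition agrees with theirs.

\begin{defi}
The category $\DS_c(X)$ of \emph{constructible syntomic modules} is the thick subcategory of $\Mod_{a^*\ecal}(\DM(X))$ generated by the $M\otimes a^*\ecal$ with $M\in\DM_c(X)$.
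\end{defi}

Applying $\rho$ and extending scalars along the counit $\rho\ecal\to\Qp$ gives a symmetric monoidal functor
\[\tilde\rho\colon\DS_c(X)\to\D_\dR(X),\qquad \tilde\rho(M\otimes a^*\ecal)=\rho M.\]

\begin{lem}\label{ff}
The functor $\tilde\rho$ is fully faithful. Its image is the thick subcategory generated by $\rho(\DM_c(X))$, and these images are stable under the six operations.
\end{lem}
\begin{proof}
Let $M,M'\in\DM_c(X)$ and put $P=a_*\sHom(M,M')\in\DM_c(K)$. For $E\in\DM(K)$, the natural map $\Hom(\un,P\otimes E)\to\Hom(M,M'\otimes a^*E)$ is bijective. Indeed, this holds for dualisable $E$, and both sides are cohomological in $E$ and commute with sums. Taking $E=\ecal$, we find
\[\Hom_{a^*\ecal}(M\otimes a^*\ecal,M'\otimes a^*\ecal)=\Hom(P^\vee,\rho_*\Qp)=\Hom(\Qp,\rho P)=\Hom(\rho M,\rho M').\]
The last equality holds because $\rho$ commutes with $a_*$ and $\sHom$. Full faithfulness follows by dévissage. The image is thick because $\DS_c(X)$ is idempotent complete. It is stable under the operations because they are exact and commute with $\rho$.
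\end{proof}

\subsection{Subquotients of smooth projective families}
For $S$ smooth and connected, let $\scal(S)$ be the category of direct summands of finite sums of sheaves $\RR^if_*\Qp(j)$, with $f\colon Y\to S$ smooth and projective. These are de Rham local systems. The categories $\scal(S)$ are stable under tensor products, duals, pullbacks and finite étale direct images.

\begin{lem}\label{char}
Let $\chi\colon G_K\to\Qp^\times$ be a subquotient of an object of $\scal(\Spec K)$. There are an integer $n\geqslant1$ and a finite extension $K'/K$ such that $\chi^n|_{G_{K'}}\in\scal(\Spec K')$.
\end{lem}
\begin{proof}
We are free to twist $\chi$ and to enlarge $K$. As $\chi$ is Hodge--Tate, one of its Tate twists has finite image on inertia, by the theorem of Tate and Sen. So we may assume that $\chi$ is unramified. By \cite{dJ} we may also assume that it is a subquotient of $\HH^i(\ov Y,\Qp(j))$, where $Y$ has a projective strictly semistable model.

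Let $q$ be the cardinality of the residue field, and let $\alpha\in\Z_p^\times$ be the value of $\chi$ on the arithmetic Frobenius. By the semistable comparison theorem \cite{Tsu}, $\alpha^{-1}$ is, up to a power of $q$, an eigenvalue of the linearised Frobenius on the Hyodo--Kato cohomology of the model. By the weight spectral sequence \cite{Mok,Nak} and by \cite{KM}, the number $\alpha$ is therefore algebraic and a unit away from $p$, and all its complex absolute values are equal to $q^{w/2}$ for some $w\in\Z$.

Let $E\subset\ov\Q_p$ be the Galois closure of $\Q(\alpha)$. In every complex embedding of $E$, complex conjugation sends each conjugate $\alpha'$ of $\alpha$ to $q^w/\alpha'$. So it defines a central element $c$ of $\mathrm{Gal}(E/\Q)$. Let $\Sigma$ be the set of $p$-adic valuations of $E$, normalised by $v(q)=1$, and let $v_0\in\Sigma$ be induced by $\ov\Q_p$. The function $s(v)=v(\alpha)$ satisfies
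\[s(v_0)=0,\qquad s(v)+s(cv)=w.\]
If $c$ fixes an element of $\Sigma$, it fixes all of them. Then $w=0$ and $s=0$, so $\alpha$ is a root of unity by Kronecker's theorem, and we are done.

Assume now that $c$ acts freely on $\Sigma$. Consider the subsets $\Phi\subset\Sigma$ with $\Sigma=\Phi\sqcup c\Phi$ and $v_0\notin\Phi$. Let $h$ be the class number of $E$. For each $\Phi$ there is $b\in E$, a unit away from $p$, with valuation $h$ on $\Phi$ and $0$ on $c\Phi$. Put
\[\pi_\Phi=q^h\,b/c(b).\]
This is an algebraic integer with all complex absolute values equal to $q^h$. Its valuation is $2h$ on $\Phi$ and $0$ on $c\Phi$. By Honda--Tate theory \cite{Tat}, there is an abelian variety over $\mathbb F_{q^{2h}}$ whose Frobenius eigenvalues are the conjugates of $\pi_\Phi$. Its slopes are $0$ and $1$, so it is ordinary.

Let $K'/K$ be unramified of degree $2h$. The canonical lift of this abelian variety \cite[Chapter V]{Mes} gives an abelian variety over $K'$ whose rational Tate module is the direct sum of an étale and a multiplicative part. The étale part $V_\Phi$ is thus an unramified object of $\scal(\Spec K')$. Frobenius acts on it semisimply, and its eigenvalues are those conjugates of $\pi_\Phi$ that are units in $\ov\Q_p$. Since $v_0\notin\Phi$, one of them is $\pi_\Phi$.

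The function $s$ is a rational linear combination of the indicator functions $1_\Phi$. Indeed, for any one $\Phi$, the function $s-w1_\Phi$ is a combination of the $1_v-1_{cv}$ with $v\neq v_0,cv_0$, and each of these is a difference of two of our indicator functions. So there are integers $n\geqslant1$ and $n_\Phi$ such that $\alpha^{2hn}\prod\pi_\Phi^{-n_\Phi}$ is a unit at all finite places. Its complex absolute values are all equal, hence equal to $1$, so it is a root of unity. After multiplying all exponents by its order we have
\[\alpha^{2hn}=\prod_\Phi\pi_\Phi^{n_\Phi}.\]
The left side is the value of $\chi^n$ on the Frobenius of $K'$. Therefore $\chi^n|_{G_{K'}}$ is a summand of the semisimple unramified representation $\bigotimes_\Phi V_\Phi^{\otimes n_\Phi}$, where negative exponents denote powers of the dual.
\end{proof}

\begin{prop}\label{obs}
Let $S$ be smooth and connected. Every lisse subquotient of an object of $\scal(S)$ is a quotient of an object of $\scal(S)$.
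\end{prop}
\begin{proof}
Let first $\Lambda$ be a lisse subsheaf of rank one of an object of $\scal(S)$. We claim that $\Lambda^{\otimes n}\in\scal(S)$ for some $n\geqslant1$. This can be checked on a connected finite étale cover $b$, because a sheaf is a summand of its image under $b_*b^*$. So we may enlarge $K$ and assume that $S$ is geometrically connected and has a rational point $x$. The Zariski closure of the geometric monodromy of a smooth projective family has semisimple identity component \cite[4.2.9]{Del71}. Hence some power $\Lambda^{\otimes m}$ is trivial on $\ov S$. It is then the pullback of the character $\Lambda_x^{\otimes m}$, and Lemma \ref{char} proves the claim.

It suffices to prove the proposition for a lisse subsheaf $W$, of rank $r\geqslant1$, of some $V\in\scal(S)$. Apply the claim to $\Lambda=\det W\subset V^{\otimes r}$, and write
\[W\simeq{\textstyle\bigwedge^{r-1}}(W^\vee)\otimes(\Lambda^\vee)^{\otimes(n-1)}\otimes\Lambda^{\otimes n}.\]
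The first two factors are quotients of tensor powers of $V^\vee$, and the last is in $\scal(S)$.
\end{proof}

\begin{cor}\label{thick}
Every lisse subquotient $W$ of an object of $\scal(S)$ lies in the thick subcategory of $\D_\dR(S)$ generated by $\scal(S)$.
\end{cor}
\begin{proof}
Take $n>N(S)+2$. Applying Proposition \ref{obs} to $W$ and to the successive kernels gives an exact sequence
\[0\to W'\to V_n\to\dots\to V_0\to W\to0\]
with $V_k\in\scal(S)$. By Corollary \ref{cd}, $\Ext^{n+1}_{\Cons_\dR(S)}(W,W')=0$. So $V_\bullet\simeq W\oplus W'[n]$ in $\D_\dR(S)$.
\end{proof}

\subsection{The image of syntomic modules}
\begin{defi}
A de Rham sheaf $F$ on $X$ is \emph{of geometric origin} if $X$ has a finite partition into smooth connected locally closed subschemes $S$ such that $F|_S$ is lisse and each of its Jordan--Hölder factors is a subquotient of an object of $\scal(S)$. We write $\Cons_\geo(X)$ for the category of these sheaves, and $\D_\geo(X)\subset\D_\dR(X)$ for the full subcategory of complexes with cohomology sheaves in $\Cons_\geo(X)$.
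\end{defi}
The condition persists when the partition is refined. Hence $\Cons_\geo(X)$ is a Serre subcategory of $\Cons_\dR(X)$, and $\D_\geo(X)$ is thick.

\begin{thm}\label{main}
For every scheme $X$ of finite type over $K$, the functor $\tilde\rho$ is an equivalence
\[\DS_c(X)\xrightarrow{\ \sim\ }\D_\geo(X).\]
\end{thm}
\begin{proof}
Let $\ccal(X)$ be the image of $\tilde\rho$. By Lemma \ref{ff} we have to show that $\ccal(X)=\D_\geo(X)$.

Let $M\in\DM_c(X)$. We show that $\rho M\in\D_\geo(X)$ by noetherian induction. Since $\rho$ commutes with pullbacks, we may assume that $X$ is reduced, and it is enough to prove the assertion on some nonempty open. At a generic point, $M$ is in the thick subcategory generated by finitely many $f_*\un(j)$ with $f$ smooth and projective. By spreading out and by continuity of $\DM_c$ \cite[Section 4.3]{CD}, the same holds on a smooth connected open $U$. As $\rho(f_*\un(j))=f_*\Qp(j)$ is in $\D_\geo(U)$, so is $\rho M|_U$. Thus $\ccal(X)\subset\D_\geo(X)$.

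Conversely, let $S$ be smooth and connected, and let $f\colon Y\to S$ be smooth and projective with $Y$ connected. The realisation of the motivic Chern class of a relatively ample line bundle is a map $\Qp\to\Qp(1)[2]$ in $\D_\dR(Y)$ that lifts the étale Chern class. By the hard Lefschetz theorem and Deligne's splitting criterion \cite{Del68}, applied in the derived category of $\Cons_\dR(S)$, we have
\[f_*\Qp\simeq\bigoplus_i\RR^if_*\Qp[-i]\quad\text{in }\D_\dR(S).\]
Hence $\scal(S)\subset\ccal(S)$. By Corollary \ref{thick}, $\ccal(S)$ contains all lisse subquotients of objects of $\scal(S)$, and so all their iterated extensions in $\Cons_\dR(S)$. Any $F\in\Cons_\geo(X)$ is an iterated extension of sheaves $k_!L$, where $k\colon S\to X$ is an immersion and $L$ is of this kind. Since $k_!$ maps $\ccal(S)$ to $\ccal(X)$, we get $F\in\ccal(X)$. Therefore $\D_\geo(X)\subset\ccal(X)$.
\end{proof}

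\begin{cor}\label{tstr}
\begin{enumerate}
\item The categories $\D_\geo(X)$ are stable under the six operations.
\item The category $\DS_c(X)$ has a standard and a perverse t-structure, for which the conservative functor $\DS_c(X)\to\D^b_c(X)$ is t-exact. The standard heart is $\Cons_\geo(X)$, and the perverse heart is a full subcategory of $\Perv(X)$.
\item Let $X$ be smooth and connected. A $\Qp$-local system $L$ on $X$ comes from $\DS_c(X)$ if and only if it is de Rham and, on some dense open $U$, its Jordan--Hölder factors are subquotients of objects of $\scal(U)$.
\end{enumerate}
\end{cor}
\begin{proof}
The first part follows from Theorem \ref{main} and Lemma \ref{ff}. Standard truncations preserve $\D_\geo(X)$ by definition. In Proposition \ref{perv}, perverse truncations were built from standard truncations, fibres and the operations, so they preserve $\D_\geo(X)$ too. In the last part, the condition is clearly necessary. If it holds, let $j\colon U\to X$ be the inclusion. Then $j^*L\in\D_\geo(U)$, so $L=\RR^0j_*j^*L$ is in $\D_\geo(X)$.
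\end{proof}

For $X=\Spec K$, this describes the representations that occur as cohomology of constructible syntomic modules. They are the de Rham representations each of whose Jordan--Hölder factors occurs in some $\HH^i(\ov Y,\Qp(j))$ with $Y$ smooth and projective. They form a Tannakian subcategory of $\Rep_\dR$, stable under subquotients and extensions.

\subsection{Comparison with the construction of Déglise and Nizioł}
Let $\ecal_\syn$ be the commutative ring spectrum of \cite{DN} (see also \cite[Appendix B]{NN}). We view it as a commutative algebra in $\DM(K)$; forgetting the $\Qp$-linear structure does not change its modules. We write $M(X)$ for the homological motive of a variety and $M(X,Y)$ for that of a pair. We use two properties of $\ecal_\syn$.
\begin{enumerate}
\item[(S1)] For every variety $X$ and $r\geqslant0$, we have $\HH^i_\syn(X,r)=\Hom(M(X),\ecal_\syn(r)[i])$ \cite[(1.1)]{DN}.
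\item[(S2)] There is a fully faithful tensor triangulated functor from the homotopy category of constructible $\ecal_\syn$-modules over $K$ to $\D^b(\Rep_\dR)$ \cite[Theorem 5.13]{DN}. It extends the étale realisation: on cohomology it sends $M(X,Y)\otimes\ecal_\syn$ to the étale homology of $(\ov X,\ov Y)$, with its usual functoriality, boundary maps and Künneth maps.
\end{enumerate}
By Lemma \ref{ff}, our algebra $\ecal$ also satisfies (S2). We show that this property determines the algebra, with all its higher coherences.

\begin{prop}\label{compare}
There is an equivalence $\ecal\simeq\ecal_\syn$ of commutative algebras in $\DM(K)$.
\end{prop}
\begin{proof}
Let $\ecal'$ be either algebra, let $\ccal$ be its $\infty$-category of constructible modules over $K$, and put $\acal=\Cons_\geo(\Spec K)$.

\emph{Step 1: $\ccal\simeq\D^b(\acal)$.} By Deligne's criterion, the functor of (S2) sends the motive of a smooth projective variety to the sum of its shifted homology groups. Its image is thus the thick subcategory generated by $\scal(\Spec K)$, which is $\D_\geo(\Spec K)$ by Corollary \ref{thick}. So $\ccal$ has a bounded t-structure whose heart is the tensor category $\acal$, and Section \ref{filt} gives a symmetric monoidal functor $\mathrm{real}\colon\D^b(\acal)\to\ccal$.

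To see that it is an equivalence, it suffices by \eqref{ext2} to kill $\Ext^2_{\Rep_\dR}(V,W)$, for $V,W\in\acal$, by a monomorphism in $\acal$. Let $H$ be the first cohomology group of a Tate curve. It is semistable and contains $\Qp$. The module $D_{\mathrm{st}}(\Sym^nH)$ has a basis $e_0,\dots,e_n$ with $Ne_0=0$ and $Ne_k=e_{k-1}$, in which $e_0$ comes from $\Qp$. If $N^n=0$ on $D_{\mathrm{st}}(V^\vee\otimes W)$, then every $x$ in this module satisfies
\[x\otimes e_0=N\Big(\sum_{k=0}^{n-1}(-1)^kN^kx\otimes e_{k+1}\Big).\]
By \eqref{ext2}, the monomorphism $W\to W\otimes\Sym^nH$ does what we need.

We thus get a symmetric monoidal functor $\sigma=\mathrm{real}^{-1}(-\otimes\ecal')\colon\DM(K)\to\Ind\D^b(\acal)$, and $\ecal'$ is the image of the unit under its right adjoint. It remains to show that $\sigma$ does not depend on $\ecal'$.

\emph{Step 2: cellular filtrations.} Let $\mathrm{Cell}$ be the category of affine varieties $X$ with a finite filtration by closed subsets $X_i$ such that $\dim X_i\leqslant i$ and the étale homology of $(\ov X_i,\ov X_{i-1})$ is concentrated in degree $i$. Morphisms respect the filtrations, and product filtrations make it symmetric monoidal. By the basic lemma of Beilinson and Nori, every filtration of an affine variety with $\dim X_i\leqslant i$ is contained in such a cellular one \cite[Sections 2.5 and 9.2]{HMS}.

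It follows that the lifts to $\mathrm{Cell}$ of a chain $X^0\to\dots\to X^n$ of affine varieties form a nonempty directed poset. Indeed, one chooses or enlarges the filtrations successively from $X^0$ to $X^n$, each time so as to contain the images of the previous one. By \cite[1.3.6]{Hin}, the forgetful functor from $\mathrm{Cell}$ to affine varieties is therefore an $\infty$-categorical localisation. It is symmetric monoidal, so a symmetric monoidal functor on affine varieties is determined by its restriction to $\mathrm{Cell}$.

For an object of $\mathrm{Cell}$, the filtered object $\sigma M(X_\bullet)$ has its $i$-th graded piece in $\acal[i]$. By Section \ref{filt}, the restriction of $\sigma\circ M$ to $\mathrm{Cell}$ factors, as a symmetric monoidal functor, as
\[\mathrm{Cell}\to\mathrm C^b(\acal)\to\D^b(\acal).\]
The first arrow is a functor between ordinary categories. By (S2) it is the cellular étale chain complex, whichever $\ecal'$ we started with. So the two functors $\sigma\circ M$ agree on smooth affine varieties. By the universal property of $\mathrm{SH}(K)$ \cite{Rob}, the two functors $\sigma$ agree.
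\end{proof}

\begin{cor}\label{syncoh}
For every variety $X$ over $K$, all $i$ and all $r\geqslant0$,
\[\HH^i_\syn(X,r)\simeq\Ext^i_{\Cons_\dR(X)}(\Qp,\Qp(r)).\]
\end{cor}
\begin{proof}
The dual of $M(X)$ is $a_*\un$, and $\rho(a_*\un)=a_*\Qp$. By (S1) and Proposition \ref{compare},
\[\HH^i_\syn(X,r)=\Hom(\rho M(X),\Qp(r)[i])=\Hom(\Qp,a_*\Qp(r)[i])=\Hom_{\D_\dR(X)}(\Qp,\Qp(r)[i]).\qedhere\]
\end{proof}

\end{document}
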